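\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf\normalsize SHORT-TIME UNIQUENESS FOR THE 3-D EULER EQUATIONS
WITH SMOOTH DATA IN A FINITE CYLINDER. A COUNTER-EXAMPLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth initial velocity need not determine the motion
of an ideal fluid in a convex container with frictionless walls, on any
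time interval however short. The container is a finite circular
cylinder, and there is no external force. The initial velocity may be a
polynomial, as close as we like to a rigid rotation. It generates
infinitely many bounded weak solutions of the Euler equations which
conserve the kinetic energy and separate at the initial time. As a
consequence, it generates no solution with vorticity in
$L^1(0,t_0;L^\infty)$, for any $t_0>0$. The cause is the curved edge
along which the wall meets the lids. In a smooth domain, or in a plane
rectangle, smooth data have exactly one solution in the same class for
a short time.
\end{abstract}

\section{Introduction}

We consider the Euler equations in a bounded domain $\Om\subset\R^3$,
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\pa_tu+(u\cdot\nabla)u+\nabla p=0,\\
\dv u=0,\\
u(0)=u_0,
\end{array}\right.
\end{equation}
with the boundary condition
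\begin{equation}\label{bc}
u\cdot n=0 .
\end{equation}
Let $H$ be the space of divergence free fields in $L^2(\Om)$ which
satisfy \eqref{bc}, and let $\|\cdot\|$ be its norm. By a \emph{weak
solution} we mean a field $u\in L^\infty(\Om\times(0,T))$, with
$u(t)\in H$ for almost all $t$, such that
\begin{equation}\label{weak}
\int_0^T\!\!\int_\Om\big(u\cdot\pa_t\phi+u\otimes u:\nabla\phi\big)\,dx\,dt
+\int_\Om u_0\cdot\phi(0)\,dx=0
\end{equation}
for all test fields
\begin{equation}\label{test}
\phi\in W^{1,1}(0,T;H)\cap L^1(0,T;H^1(\Om)),\qquad\phi(T)=0 .
\end{equation}
The test fields may slide along the boundary. This expresses that the
wall exerts only normal forces on the fluid. A weak solution is
\emph{admissible} if $\|u(t)\|\le\|u_0\|$ for almost all $t$.

If $\Om$ and $u_0$ are smooth, there is a local smooth solution
\cite{T}, and every admissible solution coincides with it by the
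weak-strong uniqueness argument \cite{L}. Without regularity the
situation is different. De Lellis and Sz\'ekelyhidi \cite{DS} found
\emph{wild} data, from which infinitely many admissible solutions
start. Wild data are dense in $L^2$ \cite{SW}. They include the flat
vortex sheet \cite{S1}, some H\"older continuous fields \cite{DRS}, and
fields close to the limits of the classical uniqueness theorems
\cite{M,CZZ}. None of these data is smooth. Smooth flows may develop
singularities \cite{CH,O,BCH}, and for compressible fluids smooth data
are known to lead to non-uniqueness after the breakdown of the
classical solution \cite{CKMS}. In all these cases a classical
solution exists first, for a positive time.

It is natural to ask whether smooth data still determine the flow, for
a short time, in the simplest containers with corners. For plane
rectangles the answer is positive, since the Yudovich theory applies
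\cite{BDT}. In three dimensions, Elgindi and Jeong \cite{EJ1,EJ2}
obtained local well-posedness, followed by blow-up, for symmetric flows
in certain domains with an edge; there the fundamental sector is acute.
The right angle is a borderline case, in which $L^\infty$ norm
inflation is known for related problems \cite{BHI}. For the finite
circular cylinder, uniqueness for smooth data, and even the existence
of a solution with bounded vorticity, have to our knowledge remained
open.

In this paper we give a negative answer to both questions. From now on
$(r,\theta,z)$ are cylindrical coordinates, and
$$\Om=\{x:\ r<1,\ 0<z<2\}.$$
The \emph{edges} are the two circles $r=1$, $z\in\{0,2\}$, and $d$ is
the distance to them. Our data are pure rotations,
\begin{equation}\label{data}
u_0=h_0(r,z)\,(-x_2,x_1,0),
\end{equation}
where $h_0\in C^\infty(\overline\Om)$ satisfies
\begin{equation}\label{hyp}
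h_0(r,2-z)=h_0(r,z),\qquad \beta:=\pa_z(h_0^2)(1,0)>0 .
\end{equation}
Thus, on the wall, the fluid turns faster as one moves away from a lid.
An example is $h_0=1+\kappa z(2-z)$, for any $\kappa>0$.

\begin{remark}
Bardos, Sz\'ekelyhidi and Wiedemann \cite{BSW} proved non-uniqueness
for a smooth datum in a plane annulus. They use only compactly
supported test fields, so that the wall may absorb tangential momentum.
Their datum has a smooth stationary solution, which is the only
admissible solution in the sense of \eqref{weak}, \eqref{test}. That
mechanism is excluded here.
\end{remark}

Our results are the following.

\begin{theorem}\label{main}
Let $u_0$ satisfy \eqref{data}, \eqref{hyp}. There are $T,c>0$ and weak
solutions $u_1,u_2,\dots$ of \eqref{euler}, \eqref{bc} on $(0,T)$ such
that
$$\|u_k(t)\|=\|u_0\|\quad\mbox{for almost all }t,$$
and no two of them coincide on any interval $(0,t_0)$. In the region
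$d>e^{-c/t^2}$ they are all equal to one axially symmetric field, which
is locally Lipschitz in $x$.
\end{theorem}

\begin{theorem}\label{none}
Let $u_0$ be as above. For no $t_0>0$ is there a weak solution on
$(0,t_0)$ such that
\begin{equation}\label{yud}
\int_0^{t_0}\sup_{p\ge2}\frac{\|\nabla u(t)\|_{L^p}}{p}\,dt<\infty .
\end{equation}
In particular, there is none with $\curl u\in L^1(0,t_0;L^\infty(\Om))$.
\end{theorem}

\begin{remark}
In Theorem \ref{none} no symmetry is required of the solution. In
Theorem \ref{main} we do not claim that the solutions are continuous,
nor that they satisfy the local energy inequality. The case $\beta<0$
is not treated.
\end{remark}

\emph{Plan of the paper}: Section \ref{red} derives both theorems from
the existence of one approximate solution with a suitable Reynolds
stress. Section \ref{ce} contains its construction.

\section{Reduction to the construction of a subsolution}\label{red}

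The role of $\beta$ is easily seen. A field of class
$C^1(\overline\Om)$ which satisfies \eqref{bc} has
$\omega_\theta=\pa_zu_r-\pa_ru_z=0$ on the edges, because $u_r$
vanishes on the wall and $u_z$ on the lids. On the other hand, the
vorticity equation at $t=0$ gives $\pa_t\omega_\theta=\beta$ on the
lower edge. So there is no $C^2$ solution. (This test of a boundary
identity at $t=0$ is applied in \cite{BC} to the condition
$\omega\times n=0$.) The argument says nothing about uniqueness, nor
about solutions whose vorticity is merely bounded. For these questions
we solve the following problem.

\begin{problem}\label{prob}
Find $T>0$, an open set $\cU\subset\Om\times(0,T)$ with non-empty time
sections $\cU_t$, a bounded field $\bar u$ with $\bar u(t)\in H$, and a
bounded symmetric matrix field $M$, with the following properties. In
$\cU$, the fields $\bar u$ and $M$ are continuous and $M$ is positive
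definite. Outside $\cU$, $M=0$. Moreover
\begin{equation}\label{sub}
\int_0^T\!\!\int_\Om\big(\bar u\cdot\pa_t\phi+(\bar u\otimes\bar u+M):
\nabla\phi\big)\,dx\,dt+\int_\Om u_0\cdot\phi(0)\,dx=0
\end{equation}
for all $\phi$ in the class \eqref{test}, and
\begin{equation}\label{suben}
\|\bar u(t)\|^2+\int_\Om\tr M(t)\,dx=\|u_0\|^2,\qquad0<t<T .
\end{equation}
\end{problem}

We use the convex integration theorem of De Lellis and Sz\'ekelyhidi
\cite{DS} in the following form.

\begin{theorem}\label{ci}
Let $(\cU,\bar u,M)$ solve Problem \ref{prob}, and let
$\mathcal V=\cU\cap\{t_1<t<t_2\}$, where $0<t_1<t_2\le T$. There are
infinitely many bounded vector fields $w$, each with a bounded,
symmetric, trace free matrix field $S$, such that $w$ and $S$ vanish
outside $\mathcal V$ and
\begin{gather}
\pa_tw+\dv S=0,\qquad\dv w=0\qquad\mbox{in }\mathcal D'(\R^3\times\R),
\label{lin}\\
(\bar u+w)\otimes(\bar u+w)=\bar u\otimes\bar u+M+S\qquad
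\mbox{a.e. in }\mathcal V .\label{con}
\end{gather}
\end{theorem}

This is the subsolution criterion of \cite[Theorem 7]{S2} and
\cite[Section 3]{BSW}, with energy density $(|\bar u|^2+\tr M)/2$. The
pairs $(w,S)$ are obtained there as weak limits of smooth solutions of
\eqref{lin} with compact support in $\mathcal V$. For this reason
\eqref{lin} holds in the whole space.

Assume that Problem \ref{prob} is solved, with the additional
properties stated in Theorem \ref{contra} below.

\begin{proof}[Proof of Theorem \ref{main}]
For each $j\ge0$ apply Theorem \ref{ci} on $(2^{-j-1}T,2^{-j}T)$, and
choose distinct fields $w_{j,1},w_{j,2},\dots$. Put
$u_k=\bar u+\sum_jw_{j,k}$. The trace of \eqref{con} gives
$|u_k|^2=|\bar u|^2+\tr M$. Hence $u_k$ is bounded and, by
\eqref{suben}, has the energy of $u_0$. By \eqref{con}, the sum of the
corresponding matrices $S$ is bounded too. The second equation in
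\eqref{lin} gives $u_k(t)\in H$. By extension and mollification, the
first may be tested with any $\phi$ in the class \eqref{test}. Adding
the result to \eqref{sub} we obtain \eqref{weak}. Finally,
$u_k=\bar u$ outside $\cU$, and the $u_k$ differ from each other on
each of the above time intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{none}]
We argue by contradiction, using the estimate of Yudovich \cite{Y}. Let
$u$ satisfy \eqref{yud}, and call $k(t)$ the integrand. Since
$(u\cdot\nabla)u\in L^1(0,t_0;L^2)$, we have $u\in W^{1,1}(0,t_0;H)$ and
$\|u(t)\|=\|u_0\|$. Let $u'$ be an admissible solution. We test its
equation with $u$ times a function of $t$. For
$Y=\|u'-u\|^2$ and $b=\sup|u'-u|$ we find
$$Y(t)\le2\int_0^t\!\!\int_\Om|u'-u|^2|\nabla u|
\le2p\,b^{2/p}\int_0^tk\,Y^{1-1/p}\,d\tau ,$$
and so $Y(t)\le b^2(2\int_0^tk)^p$. Letting $p\to\infty$, we see that
$u'=u$ as long as $\int_0^tk<1/2$. This contradicts Theorem \ref{main}.

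Suppose now that $\curl u\in L^1(0,t_0;L^\infty)$. Reflect $u$ across
the lids, $u_z$ as an odd function and the other components as even
functions. We obtain a divergence free field, tangent to the boundary
of the smooth periodic cylinder, with the same bound on the vorticity.
There $\|\nabla u\|_{L^p}\le Cp\,(\|\curl u\|_{L^p}+\|u\|)$ for
$p\ge2$, see \cite{Y}. Hence \eqref{yud} holds.
\end{proof}

\section{The counter-example}\label{ce}

Axially symmetric functions are regarded as functions of $P=(r,z)$ in
$D=(0,1)\times(0,2)$. The edges become the \emph{corners} $P_0=(1,0)$
and $(1,2)$. We set
$$y=1-r,\qquad\ell(P)=\log\frac4{d(P)}>1 .$$
We recall the axially symmetric form of the equations, in the variables
of \cite{LH}. Given $f$ on $D$, let $\psi$ solve
\begin{equation}\label{bs}
-\Big(\psi_{rr}+\frac3r\psi_r+\psi_{zz}\Big)=f,\qquad
\psi=0\ \mbox{ for }r=1,\ z=0,\ z=2 .
\end{equation}
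This is the Dirichlet problem for the Laplacian in $B^4\times(0,2)$,
where $B^4$ is the unit ball of $\R^4$. The \emph{velocity generated
by} $f$ is
$$v=-r\psi_z\,e_r+(2\psi+r\psi_r)\,e_z .$$
It belongs to $H$, and $\curl v=rf\,e_\theta$. Put
$D_t=\pa_t+v\cdot\nabla$. The field $v+r^{-1}\Gamma e_\theta$ solves the
Euler equations if $D_t\Gamma=0$ and $D_tf=r^{-4}\rho_z$, where
$\rho=\Gamma^2$. If $D_t\Gamma=0$, the vector
$G=(r^{-4}\rho_z,\,r^{-3}\rho_r)$ satisfies
\begin{equation}\label{G}
D_tG=AG,\qquad
A=\begin{pmatrix}-r\psi_{rz}+2\psi_z&\psi_{zz}\\
-3r\psi_r-r^2\psi_{rr}&r\psi_{rz}+4\psi_z\end{pmatrix}.
\end{equation}
For our data $\Gamma(0)=r^2h_0$, and the initial value of $G$ is the
Lipschitz function
$G^0=(\pa_zh_0^2,\ 4h_0^2+r\pa_rh_0^2)$. Note that $G^0_1(P_0)=\beta$.

\begin{theorem}\label{contra}
If $u_0$ satisfies \eqref{data}, \eqref{hyp}, Problem \ref{prob} has a
solution. Moreover $\cU\subset\{d<e^{-c/t^2}\}$, and $\bar u$ is
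axially symmetric and locally Lipschitz in $x$ away from the edges.
\end{theorem}

Let us describe the proof. The vorticity created near the edge produces
a strain which grows with $\ell$. The strain increases $\rho_z$, and
this creates more vorticity, as in the scenario of Luo and Hou
\cite{LH}. At the level $\ell$ the process becomes singular at a time of
order $\ell^{-1/2}$. Hence a front leaves the edge at $t=0$ and moves,
in the variable $\ell$, with speed of order $t^{-3}$. We solve the
equations up to a short distance from this front, and discard the
vorticity beyond. At the cut the shear $\Gamma_z$ has size $t^{-18/5}$,
which is much larger than $t^{-3}$. This allows us to take from the
shear more energy than is needed to absorb the error in a positive
stress. A vortex sheet is used as a source of energy in a similar way
in \cite{S1}.

Below, $C$ and $c$ are positive constants which depend only on $h_0$,
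and $a\asymp b$ means $cb\le a\le Cb$.

\subsection*{The leading order equation}

The strain accumulated at the level $\ell$ will be close to the
solution $s(\ell,t)$ of
\begin{equation}\label{model}
s=\mathcal L[1],\qquad
\mathcal L[g](\ell,t)=\frac{2\beta}\pi\int_0^\ell\!\!\int_0^t
(t-t')\,(e^sg)(\ell',t')\,dt'\,d\ell' .
\end{equation}
Reductions of this kind go back to Elgindi \cite{E}; see also
\cite{BHI}. We look for $s=F(\xi)$, $\xi=t^2\ell$. This leads to
\begin{equation}\label{ode}
4\xi^2F'''+10\xi F''+2F'=\frac{2\beta}\pi e^F,\qquad F(0)=0 .
\end{equation}
If $F=\sum_{n\ge1}a_n\xi^n$, then $2n^2(2n-1)a_n$ is the coefficient of
$\xi^{n-1}$ on the right hand side. So all $a_n$ are positive, and the
series is majorized by the solution of $F'=(2\beta/\pi)e^F$. Let
$\xi_*>0$ be its radius of convergence. We show below that $\xi_*$ is
finite. The scaling $u\to\kappa u(x,\kappa t)$ multiplies $\beta$ by
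$\kappa^2$ and divides $\xi_*$ by $\kappa^2$. Hence we may assume that
$\xi_*=1$. For $\delta:=1-t^2\ell>0$ we define
\begin{gather*}
\eta=\pa_\ell s,\qquad\Lambda=\pa_ts,\qquad
Z=\frac\pi2\,\pa_t\eta=\beta\int_0^te^s\,dt',\\
\mu=\eta\,e^{s/6},\qquad W=\beta\int_0^te^s\mu\,dt' .
\end{gather*}
These functions are non-negative and non-decreasing in $\ell$ and $t$.
Moreover $\Lambda=\frac2\pi\int_0^\ell Z\,d\ell'$.

\begin{lemma}\label{lmodel}
The radius $\xi_*$ is finite. With the above normalization,
\begin{equation}\label{sizes}
e^s\asymp\delta^{-3},\quad\eta\asymp t^2\delta^{-1},\quad
\Lambda\asymp t\ell\,\delta^{-1},\quad Z\asymp t\,\delta^{-2},\quad
W\asymp Z\mu .
\end{equation}
The logarithmic derivatives of $e^s,\eta,Z,\mu$ with respect to $\ell$
are at most $C\eta$. Finally, there is a constant $q<1$ such that
\begin{equation}\label{gain}
\frac2\pi\int_0^t\!\!\int_0^\ell W\,d\ell'\,dt'=\mathcal L[\mu]\le q\,\mu .
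\end{equation}
\end{lemma}

\begin{proof}
Fix $\xi_0\in(0,\xi_*)$ and work on $[\xi_0,\xi_*)$. All derivatives of
$F$ are positive and increasing. Hence $F'\le C\xi F''$ and
$F''\le C\xi F'''$, and \eqref{ode} gives $\xi^2F'''\asymp e^F$.

Suppose that $F'''\ge ce^{aF}$ for some $a>0$. Then
$(F'F'')'\ge c(e^{aF})'$, so $F'F''\ge ce^{aF}$. Multiplying by $F'$
and integrating again, we get $F'\ge ce^{aF/3}$. This is impossible on
an unbounded interval. If $\xi_*=\infty$, then $F\ge a_1\xi$ shows that
the assumption holds with $a=1/2$. Thus $\xi_*<\infty$, and the
assumption holds with $a=1$. Moreover $F\to\infty$ as $\xi\to\xi_*$.
Otherwise \eqref{ode} would continue $F$ analytically past $\xi_*$,
against Pringsheim's theorem.

From $F'\ge ce^{F/3}$ we obtain $F'''\le C(e^{2F/3})'$, hence
$F''\le Ce^{2F/3}\le C(e^{F/3})'$, hence $F'\le Ce^{F/3}$. Therefore
$F'\asymp e^{F/3}$, $F''\asymp e^{2F/3}$ and
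$\xi_*-\xi\asymp e^{-F/3}$. Since $\eta=t^2F'$, $\Lambda=2t\ell F'$ and
$Z=\pi t(F'+\xi F'')$, the first four relations in \eqref{sizes}
follow. Clearly $W\le Z\mu$. For the opposite bound we integrate only
over $t(1-\delta/2)\le t'\le t$, where $1-t'^2\ell\le2\delta$. The
statement on logarithmic derivatives follows from $\pa_\ell s=\eta$,
$\pa_\ell Z\le\eta Z$ and $F''\le CF'^2$.

Differentiating $\pa_t^2\eta=(2\beta/\pi)e^s$ with respect to $\ell$,
we find $\mathcal L[\eta]=\eta-t^2F'(0)$. Fix $(\ell,t)$ and put
$\bar s=s(\ell,t)$. Then
$$\mu-\mathcal L[\mu]=t^2F'(0)\,e^{\bar s/6}
+\mathcal L\big[\eta\,(e^{\bar s/6}-e^{s/6})\big],$$
and the last integrand is non-negative. Let $L$ be a large constant. If
$\delta\ge1/(4L)$, the first term is at least $c\mu$. If
$\delta<1/(4L)$, we restrict the integral to
$$\ell(1-\delta)\le\ell'\le\ell,\qquad
t(1-2L\delta)\le t'\le t(1-L\delta).$$
There $L\delta\le1-t'^2\ell'\le(4L+2)\delta$. By \eqref{sizes} we can
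fix $L$ so that $e^{s/6}\le\frac12e^{\bar s/6}$ on this rectangle. The
integral is then at least
$c\,(\ell\delta)(t\delta)^2\delta^{-3}\,t^2\delta^{-1}e^{\bar s/6}
\ge c\mu$.
\end{proof}

We shall cut the vorticity where $\delta=t^{6/5}$, that is, at the level
$$\ell_c(t)=t^{-2}-t^{-4/5}.$$
For small $t$ we have $t^{-3}\le-\ell_c'(t)\le2t^{-3}$. In the range
$0\le\ell\le\ell_c(t)+t^{-1/2}$ we have $\delta\ge t^{6/5}/2$, and
therefore
\begin{equation}\label{range}
e^s\le Ct^{-18/5},\quad\Lambda\le Ct^{-11/5},\quad Z\le Ct^{-7/5},\quad
\eta\le Ct^{4/5},\quad\mu\le Ct^{1/5}.
\end{equation}
By treating the cases $\delta\ge1/2$ and $t^2\ell>1/2$ separately, we
also get in this range
\begin{equation}\label{poly}
e^s\le C(1+\ell)^{9/5}.
\end{equation}
The following consequence of Lemma \ref{lmodel} will be used without
comment. If $\ell\le\ell_c(t)$ is changed by at most $C\log(1/t)$, then
$e^s,\eta,Z,\mu$ change, at any time $\tau\le t$, by a factor
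$1+O(t^{4/5}\log(1/t))$.

\subsection*{The velocity near a corner}

The next lemma is a version, for second derivatives, of the expansion
of Kiselev and \v Sver\'ak \cite{KS}; compare \cite{E,EJ1}. We fix
$\alpha=1/12$ and $J=\operatorname{diag}(1,-1)$. We denote by $B_P$ and
$B_P^*$ the sets of points of $\overline D$ within distance $d(P)/4$ and
$d(P)/2$ of $P$. Matrices are measured in the operator norm, and
$\nabla v$ stands for the Jacobian of $(v_r,v_z)$ with respect to
$(r,z)$.

\begin{lemma}\label{lell}
Let $m>0$ be a locally Lipschitz function on $[0,\infty)$ with
$0\le m'\le m/8$, and let $|f(Q)|\le m(\ell(Q))$ in $D$. Fix
$P\in\overline D\setminus\{P_0\}$ with $z\le1$. Write $d=d(P)$ and
$m_P=m(\ell(P))$, and assume that
$d^\alpha[f]_{C^\alpha(B_P^*)}\le Nm_P$, where $N\ge1$. Put
$$\lambda=\frac4\pi\int_{D\cap\{d^2<y^2+z^2<1\}}
\frac{yz}{(y^2+z^2)^2}\,f\,dy\,dz .$$
Then, on $B_P$,
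$$|A-\lambda J|+|\nabla v-\lambda J|+d^\alpha[A]_{C^\alpha(B_P)}
\le CNm_P ,$$
and $|v(P)|\le(|\lambda|+CNm_P)\,d$.
\end{lemma}

\begin{proof}
Since $m(\ell)\le m(0)e^{\ell/8}$, we have $\|f\|_{L^6}\le Cm(0)$. Odd
reflection across the lids turns \eqref{bs} into a Dirichlet problem in
a smooth periodic domain of dimension five. The $W^{2,6}$ estimate
gives
\begin{equation}\label{c1}
\|\psi\|_{C^{1,1/6}}\le Cm(0).
\end{equation}
We claim that $\tilde\psi=\psi-\lambda yz$ satisfies
\begin{equation}\label{claim}
\sum_{k=0}^2d^{k-2}\sup_{B_P}|\nabla^k\tilde\psi|
+d^\alpha[\nabla^2\tilde\psi]_{C^\alpha(B_P)}\le CNm_P .
\end{equation}
The lemma follows from this and from the formulas for $v$ and $A$,
because $d|\lambda|\le Cd\,\ell(P)\,m_P\le Cm_P$.

If $d\ge1/20$, then $|\lambda|\le Cm_P$, and \eqref{claim} is the local
Schauder estimate in five dimensions. Let $d<1/20$, and use the
coordinates $Q=(y,z)$ in the positive quadrant. Take a cut-off function
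$\varpi$ equal to $1$ for $|Q|\le1/4$ and to $0$ for $|Q|\ge1/2$. Since
$\nabla\psi(P_0)=0$, \eqref{c1} shows that
$$-(\pa_y^2+\pa_z^2)(\varpi\psi)=\varpi f+f_1,\qquad
|f_1(Q)|\le Cm(0)|Q|^{1/6},$$
with $f_1=0$ for $|Q|\ge1/2$. In complex notation, the Green function
of the quadrant is
$\frac1{2\pi}\log\big(|Q^2-\overline{Q'}{}^2|/|Q^2-Q'^2|\big)$.
Let $Q\in B_P^*$. For $|Q'|\ge3d$ the Green function equals
$$\frac4\pi\,\frac{yz\,y'z'}{|Q'|^4}+O\Big(\frac{d^4}{|Q'|^4}\Big),$$
and the right hand side of the equation is bounded by $Cm_P$. For
$|Q'|\le3d$ the Green function lies between $0$ and
$\log(5d/|Q-Q'|)$, and the right hand side is bounded by
$Cm_P(d/|Q'|)^{1/8}$. On integrating, we find a coefficient of $yz$
which differs from $\lambda$ by at most $Cm_P$, and a remainder bounded
by $Cm_Pd^2$. Thus $|\tilde\psi|\le Cm_Pd^2$ on $B_P^*$.

The set $B_P^*$ meets at most one side of the quadrant, and
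$\tilde\psi$ vanishes there. Moreover
$-(\pa_y^2+\pa_z^2)\tilde\psi=f+3\psi_r/r$. The plane Schauder
estimate, together with \eqref{c1}, gives \eqref{claim}.
\end{proof}

\subsection*{The flow outside the front}

Let $\cO$ be the set of $(P,t)\in\overline D\times[0,T]$ such that $P$
is not a corner and $\ell(P)\le\ell_c(t)$, where $\ell_c(0)=\infty$.
On $\cO$ the functions $s,Z,\dots$ are evaluated at $(\ell(P),t)$. Fix
a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on
$(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put
$\chi=\chi_0(\ell(P)-\ell_c(t))$.

Given $\zeta$ on $\cO$, let $\psi,v,A$ be generated by $f=\chi\zeta$,
extended by zero. For given $(P,t)$, we denote by $X(\tau)$ the
trajectory of $v$ with $X(t)=P$. We denote by $G(\tau)$ the solution of
\eqref{G} along $X$ with $G(0)=G^0(X(0))$.

\begin{lemma}\label{lfix}
For small $T$ there is a continuous function $\zeta$ on $\cO$, odd with
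respect to $z=1$, with the following properties.
\begin{itemize}
\item[i)] $|\zeta|\le CZ$, $\ \|\psi(t)\|_{C^1}\le Ct$, and
$|\nabla v|+|v|/d\le Ct^{-11/5}$ in $D$.
\item[ii)] If $(P,t)\in\cO$, then $(X(\tau),\tau)\in\cO$ for
$0\le\tau\le t$. Both $|\ell(X(\tau))-\ell(P)|$ and
$\int_0^t|\nabla v(X(\tau),\tau)|\,d\tau$ are at most $s+1$.
\item[iii)] In $\cO$ we have $\zeta(P,t)=\int_0^tG_1(\tau)\,d\tau$. If
moreover $|P-P_0|\le c$, then $G_1(t)\asymp e^s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cK$ be the set of continuous functions $\zeta$ on $\cO$, odd with
respect to $z=1$, such that
\begin{align}
|\zeta-Z|&\le KW+K_0\sqrt d\,Z&&\mbox{for }z\le1,\label{K1}\\
|\zeta(P,t)-\zeta(Q,t)|&\le K_1Ze^{s/6}\big(|P-Q|/d\big)^\alpha
&&\mbox{for }|P-Q|\le d/2 .\label{K2}
\end{align}
Here $d$, $Z$, $s$ refer to $P$, and both points lie in $\cO$. The set
$\cK$ is convex, and closed under locally uniform convergence. For
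$K_0\ge2$ and large $K_1$ it contains $(1-z)Z$.

We shall choose first $K_0$ and $K_1$, then $K$, then $T$. In this
proof $C_1$ denotes constants which may depend on $K_0,K_1$, but not on
$K$. The symbol $o(1)$ denotes quantities which tend to zero uniformly
as $T\to0$, for fixed $K_0,K_1,K$. We show that
$\Phi\zeta(P,t)=\int_0^tG_1\,d\tau$ has a fixed point in $\cK$.

\emph{The velocity.} Let $\zeta\in\cK$. Since $K\mu=o(1)$, we have
$|\zeta|\le3K_0Z$. We apply Lemma \ref{lell} with
$m(\ell)=3K_0Z(\min\{\ell,\ell_c\},t)$. By \eqref{K2} and
$|\nabla\chi|\le C/d$, we may take $Nm_P=C_1Ze^{s/6}$, evaluated at
$\min\{\ell(P),\ell_c\}$. Also $|\lambda|\le3K_0\Lambda(\ell_c,t)$.
Hence \eqref{range} gives
\begin{equation}\label{glob}
|\nabla v|+|v|/d\le C_1t^{-11/5}\quad\mbox{in }D .
\end{equation}
Now let $(P,t)\in\cO$. In polar coordinates, the kernel which defines
$\lambda$ has angular integral $2/\pi$. Since $\chi=1$ at all levels
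below $\ell(P)-1$, \eqref{K1} yields $|\lambda-\Lambda|\le E_1+C_1Z$,
where
$$E_1=\frac{2K}\pi\int_0^\ell W\,d\ell' .$$
Put $E_2=C_1Ze^{s/6}$. We have obtained that, at $P$, the matrix $A$
differs by at most $E_2$ from a matrix $\lambda_1J$ with
$|\lambda_1-\Lambda|\le E_1$. Moreover
\begin{equation}\label{loc}
\max\Big\{\sup_{B_P}|\nabla v|,\ \frac{|v(P)|}d\Big\}\le\Lambda+E_1+E_2,
\qquad d^\alpha[A]_{C^\alpha(B_P)}\le E_2 .
\end{equation}
By symmetry these bounds also hold for $z\ge1$. The functions $E_1,E_2$
are non-decreasing in $\ell$, and by \eqref{gain}
\begin{equation}\label{err}
\int_0^tE_1\,d\tau\le qK\mu,\qquad\int_0^tE_2\,d\tau\le C_1\mu .
\end{equation}

\emph{The trajectories.} Fix $(P,t)\in\cO$ with $t>0$. Put
$\ell=\ell(P)$ and $L=s(\ell,t)+1\le C\log(1/t)$. The field $v$ is
tangent to $\pa D$ and to the line $z=1$. By \eqref{glob},
$\ell(X(\tau))-\ell_c(\tau)$ is increasing in $\tau$. So the trajectory
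lies in $\cO$ for $\tau\le t$. As long as
$|\ell(X(\tau))-\ell|\le L$, going backward from $t$, \eqref{loc} and
\eqref{err} bound the variation of $\ell(X)$ by
$$\int_0^t(\Lambda+E_1+E_2)(\ell+L,\tau)\,d\tau=s(\ell,t)+o(1)<L .$$
Hence this condition holds down to $\tau=0$. The same integral bounds
$\int_0^t\sup_{B_{X(\tau)}}|\nabla v|\,d\tau$. This proves ii).

\emph{The bound \eqref{K1}.} Let $z\le1$. We have
$|\Lambda(\ell(X(\tau)),\tau)-\Lambda(\ell,\tau)|\le
L\,\pa_t\eta(\ell+L,\tau)$, and $L\eta(\ell,t)\le C\mu(\ell,t)$.
Therefore
$$A(X(\tau),\tau)=\big(\Lambda(\ell,\tau)+a(\tau)\big)J+A'(\tau),$$
where
$$\int_0^\tau|a|\le(q+o(1))K\mu(\ell,\tau),\qquad
\int_0^t|A'|\le C_1\mu(\ell,t).$$
Both integrals are $o(1)$. So the propagator of \eqref{G} from $\tau'$
to $\tau\ge\tau'$ has norm at most $2e^{s(\ell,\tau)-s(\ell,\tau')}$.
In particular
\begin{equation}\label{Gb}
|G(\tau)|\le Ce^{s(\ell,\tau)},\qquad|\Phi\zeta|\le CZ .
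\end{equation}
The first component of \eqref{G} now gives
$$G_1(\tau)=\exp\Big(s(\ell,\tau)+\int_0^\tau a\Big)
\Big(G_1^0(X(0))+O\Big(\int_0^\tau|A'|\Big)\Big).$$
By \eqref{poly}, $|X(0)-P_0|\le d\,e^L\le C\sqrt d$. Hence
\begin{equation}\label{G1}
\Big|\frac{G_1(\tau)}{\beta e^{s(\ell,\tau)}}-1\Big|
\le(q+o(1))K\mu(\ell,\tau)+C_1\mu(\ell,t)+C\sqrt d .
\end{equation}
We multiply by $\beta e^{s(\ell,\tau)}$, integrate, and use
$Z\mu\le CW$. This gives
$$|\Phi\zeta-Z|\le\big((q+o(1))K+C_1\big)W+C\sqrt d\,Z .$$
So $\Phi\zeta$ satisfies \eqref{K1} if $K_0\ge C$, $(1-q)K>2C_1$, and
$T$ is small.

\emph{The bound \eqref{K2}.} Put $\gamma=e^{2L}|P-Q|/d$. Since
$2\alpha=1/6$, it suffices to prove
\begin{equation}\label{hol}
|\Phi\zeta(P,t)-\Phi\zeta(Q,t)|\le CZ\gamma^\alpha
\end{equation}
with $C$ independent of $K_0,K_1,K$. If $\gamma\ge1/4$, this follows
from \eqref{Gb}. Let $\gamma<1/4$, and let $\tilde X,\tilde G$
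correspond to $Q$. As long as $\tilde X\in B_X$, going backward from
$t$, we have $|X-\tilde X|\le e^L|P-Q|\le\gamma\,d(X)$. Hence this
holds on $[0,t]$. By \eqref{loc},
$|A(X)-A(\tilde X)|\le E_2(\ell+L,\tau)\gamma^\alpha$. Duhamel's
formula and \eqref{Gb} give
$$|G(\tau)-\tilde G(\tau)|\le Ce^{s(\ell,\tau)}
\big(1+C_1\mu(\ell,t)\big)\gamma^\alpha .$$
Since $C_1\mu=o(1)$, integration in $\tau$ proves \eqref{hol}. Clearly
$\Phi\zeta$ is odd.

\emph{The fixed point.} Let $(P,t)$ range over a compact subset of
$\cO$. The trajectories then stay away from the corners, and $v$,
$\nabla v$, $A$, $G$ are bounded along them, uniformly in
$\zeta\in\cK$. So $\Phi\zeta$ is uniformly Lipschitz along
trajectories. Together with \eqref{K2}, this shows that $\Phi(\cK)$ is
locally equicontinuous. Hence it is a relatively compact subset of
$\cK$.

If $\zeta_n\to\zeta$ in $\cK$, then $\chi\zeta_n\to\chi\zeta$ uniformly
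in $D$ for each $t>0$. By \eqref{c1} and \eqref{claim},
$\psi_n\to\psi$ in $C^1$, and locally in $C^2$ away from the corners.
The same argument shows that $\nabla v$ and $A$ are continuous for
$t>0$ away from the corners. Gronwall's lemma and dominated convergence
give $\Phi\zeta_n\to\Phi\zeta$ pointwise, hence locally uniformly. By
the Schauder--Tychonoff theorem, $\Phi$ has a fixed point. For it, i)
follows from \eqref{Gb}, \eqref{c1} and \eqref{glob}, and iii) from
\eqref{G1}.
\end{proof}

From now on $\zeta$ and $v$ are given by Lemma \ref{lfix}. We put
$$\varepsilon(t)=4e^{-\ell_c(t)},\qquad\sigma(t)=\varepsilon(t)/t .$$
Thus $\chi=0$ for $d\le\varepsilon$ and $\chi=1$ for $d\ge3\varepsilon$.
For each fixed $j$, the function $t^{-j}\varepsilon(t)$ is increasing
near $t=0$. We decrease $T$ whenever necessary.

\begin{lemma}\label{lapp}
Put $\Gamma(P,t)=(r^2h_0)(X(0))$ and $U=v+r^{-1}\Gamma e_\theta$. Then
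$U$ is bounded, it is locally Lipschitz in $x$ away from the edges, and
$U(t)\to u_0$ in $L^2$ as $t\to0$. On each interval $[t_0,T]$ with
$t_0>0$, $\nabla U$ and $\pa_tU$ are bounded in $L^2(\Om)$. Moreover
\begin{equation}\label{forced}
\pa_tU+\dv(U\otimes U)+\nabla p=\mathcal F e_r .
\end{equation}
The axially symmetric function $\mathcal F$ is continuous in
$\Om\times(0,T]$. It vanishes unless $y\le3\varepsilon$ and
$\min\{z,2-z\}\le3\varepsilon$, and
\begin{equation}\label{small}
|\mathcal F|\le C\varepsilon t^{-5},\qquad
\big|\,\|U(t)\|^2-\|u_0\|^2\big|\le C\sigma^4t^{-11/5}.
\end{equation}
\end{lemma}

\begin{proof}
Let $0<d(P)<\varepsilon(t)$. By i),
$|\ell(X(\tau))-\ell(P)|\le C\tau^{-6/5}$. So there is a time
$t_1\in(0,t)$ at which $\ell(X(t_1))=\ell_c(t_1)$, and
$\ell(P)\ge t_1^{-2}/2$. Before $t_1$ we can use ii). In particular
$X(0)$ is defined, and
$$\int_0^t|\nabla v(X(\tau),\tau)|\,d\tau\le Ct_1^{-6/5}
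\le C\ell(P)^{3/5}.$$
By ii) and \eqref{poly}, the last bound also holds in $\cO$. Hence the
map $P\to X(0)$ is of class $C^1$ away from the corners, with gradient
at most $\exp(C\ell^{3/5})$. This function belongs to every $L^p$,
$p<\infty$. By i), $|v|+|v_r/r|\le Ct$. So $|X(0)-P|\le Ct^2$, and the
radial coordinates of $X(0)$ and $P$ are comparable. This proves the
assertions on $U$ and $\nabla U$. Since $D_t\Gamma=0$, it also proves
the assertion on $\pa_tU_\theta$.

If $d(P)\le3\varepsilon(t)$, we apply ii) and \eqref{range} at the time
$t$, or at the time $t_1$. We find $d(X(0))\le C\varepsilon(t)t^{-18/5}$.
Thus $\rho=\Gamma^2$ and $\rho_*=h_0(P_0)^2$ satisfy
\begin{equation}\label{osc}
|\rho-\rho_*|\le C\varepsilon t^{-18/5}\qquad\mbox{for }d\le3\varepsilon .
\end{equation}
By \eqref{G} and iii), $D_t\zeta=r^{-4}\rho_z$ in $\cO$. Therefore
$$\mathcal E:=D_t(\chi\zeta)-r^{-4}\rho_z
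=\zeta\,D_t\chi-(1-\chi)\,r^{-4}\rho_z .$$
This function is odd with respect to $z=1$, and vanishes for
$d\ge3\varepsilon$. We define
$$\mathcal F(r,z,t)=-r\int_z^1\mathcal E(r,z',t)\,dz' .$$
It has the stated continuity and support. We have
$|\zeta D_t\chi|\le Ct^{-7/5}t^{-3}$. In the other term we write
$\rho_z=(\rho-\rho_*)_z$, integrate by parts, and use \eqref{osc} and
$|\chi_z|\le C/\varepsilon$. This gives
$|\mathcal F|\le C\varepsilon t^{-5}$.

On $[t_0,T]$ the function $D_t(\chi\zeta)$ is bounded, and
$\omega=\curl v$ satisfies
$\pa_t\omega=\curl(v\times\omega)+rD_t(\chi\zeta)\,e_\theta$. Hence
$\pa_tv$ is the sum of the projection of $v\times\omega$ onto $H$ and
of the velocity generated by $D_t(\chi\zeta)$. So it is bounded in
$L^2$. The angular component of
$\pa_tU+(U\cdot\nabla)U-\mathcal Fe_r$ is $r^{-1}D_t\Gamma=0$. The
remaining part is
$\pa_tv+(v\cdot\nabla)v-(r^{-3}\rho+\mathcal F)e_r$. Off the axis, its
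curl is $(r\mathcal E-\mathcal F_z)e_\theta=0$. The field is in $L^2$
and the axis has zero capacity, so it is a gradient in $\Om$. This
proves \eqref{forced}.

Finally, $\frac d{dt}\|U\|^2=2\int_\Om\mathcal Fv_r\,dx$. The support of
$\mathcal F$ has volume at most $C\varepsilon^2$, and there
$|v|\le C\varepsilon t^{-11/5}$. So the derivative is bounded by the
increasing function $C\varepsilon^4t^{-36/5}$. Its integral is at most
$C\varepsilon^4t^{-31/5}=C\sigma^4t^{-11/5}$.
\end{proof}

\subsection*{The Reynolds stress}

\begin{proof}[Proof of Theorem \ref{contra}]
After the reflection $x_2\to-x_2$, if necessary, we have
$h_0(P_0)>0$. Fix a non-negative function
$g_0\in C_c^\infty((1,2)^2)$, not identically zero. Define
$$g=\sigma^2g_0(y/\sigma,z/\sigma),\qquad b=g_z/r,\qquad
\bar u=U+b\,e_\theta .$$
Then $\bar u(t)\in H$, $|b|\le C\sigma$ and $|g_t|\le C\sigma^2t^{-3}$.

We first compute the energy. On the support of $g$ we have
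$\ell=\ell_c-\log(1/t)+O(1)$. So this support lies in $\cO$, and
$\delta\asymp t^{6/5}$ there. By iii) and \eqref{sizes},
$\Gamma_z=r^4G_1/(2\Gamma)\asymp t^{-18/5}$ on it. Hence
$$-\int_\Om U_\theta\,b\,dx=\int_\Om\frac{\Gamma_z\,g}{r^2}\,dx
\asymp\sigma^4t^{-18/5}.$$
Since $\int_\Om b^2dx\le C\sigma^4$, the second estimate in
\eqref{small} shows that, for small $T$,
\begin{equation}\label{def}
\Delta(t):=\|u_0\|^2-\|\bar u(t)\|^2\asymp\sigma^4t^{-18/5}.
\end{equation}

Next we compute the error in the equation. For an axially symmetric
function $\varphi$ put $I[\varphi]=r^{-1}\int_0^rr'\varphi\,dr'$. Then
\begin{gather*}
\dv(I[\varphi]\,e_r\otimes e_r)=\varphi\,e_r,\qquad
\dv(\varphi\,e_\theta\otimes e_\theta)=-r^{-1}\varphi\,e_r,\\
\dv\big(\varphi\,(e_\theta\otimes e_z+e_z\otimes e_\theta)\big)
=\varphi_z\,e_\theta .
\end{gather*}
By \eqref{forced}, it follows that
\begin{equation}\label{R}
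\pa_t\bar u+\dv(\bar u\otimes\bar u)+\nabla p=\dv R,
\end{equation}
where
\begin{align*}
R={}&I\big[\mathcal F-r^{-1}(2U_\theta b+b^2)\big]\,e_r\otimes e_r\\
&+r^{-1}g_t\,(e_\theta\otimes e_z+e_z\otimes e_\theta)
+b\,(v\otimes e_\theta+e_\theta\otimes v).
\end{align*}
This matrix is continuous in $\Om\times(0,T)$, and it vanishes outside
$$\cU=\big\{(x,t)\in\Om\times(0,T):\ y<2\sigma(t),\
\min\{z,2-z\}<2\sigma(t)\big\}.$$
By \eqref{small} and i),
\begin{equation}\label{Rb}
|R|\le C\big(\varepsilon^2t^{-5}+\sigma^2+\sigma^2t^{-3}
+\sigma^2t^{-11/5}\big)\le C\sigma^2t^{-3}.
\end{equation}

We now set $M=k(t)\,\mathrm{Id}-R$ in $\cU$ and $M=0$ elsewhere, where
$$k(t)=\frac1{3|\cU_t|}\Big(\Delta(t)+\int_\Om\tr R\,dx\Big).$$
The function $k$ is continuous, and \eqref{suben} holds by
construction. Since $|\cU_t|\asymp\sigma^2$, \eqref{def} and \eqref{Rb}
give $k\asymp\sigma^2t^{-18/5}$. Because $18/5>3$, the matrix $M$ is
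positive definite in $\cU$ for small $T$. It is also bounded.

It remains to check \eqref{sub}. Multiply \eqref{R} by a field $\phi$
in the class \eqref{test}, and integrate by parts over
$\Om\times(t_0,T)$. No terms on $\pa\Om$ appear. Indeed,
$\bar u\cdot n=0$, and the last two terms of $R$ vanish near $\pa\Om$.
The first term of $R$ is integrated by parts in $r$ only, and
$\phi_r=0$ for $r=1$. The term $k\,\mathrm{Id}$ does not contribute to
\eqref{sub}, because $\dv\phi=0$. Since $\bar u(t_0)\to u_0$ in $L^2$
as $t_0\to0$, \eqref{sub} follows.

Finally, in $\cU$ we have $d<3\sigma(t)<e^{-1/(2t^2)}$. Returning to
the original unit of time, we obtain $d<e^{-c/t^2}$.
\end{proof}

\end{document}
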